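\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\title[Class Field Towers and Surfaces of Large Systole]{Class Field Towers\\ and Surfaces of Large Systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{dff}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\sys}{\mathrm{sys}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\nrd}{\mathrm{nrd}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fl}{\mathfrak{l}}
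\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{abstract}
Congruence covers of a closed arithmetic surface have systole at least $\frac43\log g-O(1)$, where $g$ is the genus. We show that every sufficiently large genus contains a closed hyperbolic surface with systole at least $\left(\frac43+\frac1{225}\right)\log g$. Below this bound, the primitive length spectrum can be prescribed exactly, with up to $g^{0.33}$ curves.

The construction enlarges principal congruence subgroups over the fields of a class field tower by a group of central signs, and then glues the resulting surfaces along slits.
\end{abstract}

\maketitle

\section{Introduction}

We study an extremal problem for hyperbolic surfaces that has a well-known counterpart for graphs. The \emph{girth} of a $k$-regular graph on $n$ vertices, that is, the length of its shortest cycle, is at most
\[
(2+o(1))\log_{k-1}n .
\]
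Erd\H{o}s and Sachs \cite{ES} reached the constant $1$ by a combinatorial argument, and arithmetic constructions \cite{Wei,LPS} reached $\frac43$. Two recent preprints \cite{G1,G2} obtain $\frac{69}{50}$ in every degree and $\frac85$ in degrees of the form $q^3+1$.

For a hyperbolic surface $S$, the role of the girth is played by the \emph{systole} $\sys(S)$, the length of a shortest closed geodesic. If $S$ is closed of genus $g$, a comparison of areas gives
\[
\sys(S)\le 2\log(4g-2).
\]
Buser and Sarnak \cite{BS} showed that principal congruence covers of certain arithmetic surfaces satisfy
\[
\sys(S)\ge \tfrac43\log g-O(1).
\]
Katz, Schaps and Vishne \cite{KSV} extended this to all closed arithmetic surfaces, and Makisumi \cite{Mak} proved that $\frac43$ cannot be improved for such covers of a fixed surface. We know of no larger constant in the literature.

Petri and Walker \cite{PW} adapted the Erd\H{o}s--Sachs argument to surfaces. They obtained cusped surfaces with systole at least $\log g-\log\log g-C$, and closed surfaces with systole at least $(1-o(1))\log g$, along a sequence of genera. Their method also produces geodesics of chosen lengths of the form $2\cosh^{-1}(k/2)$ with $k$ an integer, exactly in the cusped case and approximately in the closed case. In \emph{every} large genus, the constant $\frac{19}{120}$ is due to Katz and Sabourau \cite{KS}, the constant $\frac29$ to Liu and Petri \cite{LP}, and the bound $\log g-12\log\log g$ to Cai \cite{Cai}.

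Our goal is to pass the constant $\frac43$ in every large genus (see Corollary \ref{cor_main}). Precisely, for all sufficiently large $g$ we construct a closed hyperbolic surface of genus $g$ with systole at least
\[
L=\left(\frac43+\frac1{225}\right)\log g .
\]
More generally, let $n+k\le g^{0.33}$ and let $\lambda_1,\dots,\lambda_k$ be arbitrary real numbers in $(0,L)$, with repetitions allowed. We construct a surface of genus $g$ with $n$ cusps that has exactly $k$ primitive closed geodesics shorter than $L$, of lengths $\lambda_1,\dots,\lambda_k$. We do not close the gap to the upper bound, whose constant remains $2$.

The idea is as follows. In the principal congruence subgroup of level $\beta$ over a totally real field $K$, every trace $t$ satisfies $t\equiv2 \pmod{\beta^2}$. Buser and Sarnak's argument, in the form of \cite{KSV}, bounds $t$ from below by taking the norm of the integer $(2-t)/\beta^2$. If we allow matrices that are congruent to $-1$ at some primes dividing $\beta$, the genus drops, but $(2-t)/\beta^2$ acquires poles. We group the primes in pairs so that the poles cancel in the trace down to a subfield $E$ of bounded index. Taking the norm from $E$ then gives almost the same bound for $t$, and each pair halves the area. The index $[K:E]$ is chosen so large that nearly all primes can be paired for statistical reasons.

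A saving of a factor $2$ per pair changes the constant only if the number of pairs is proportional to $\log g$. So we need fields of large degree and bounded root discriminant with many primes of bounded norm. These come from the Golod--Shafarevich theorem, in the form used by Hajir, Maire and Ramakrishna \cite{HMR}. The plan of accumulating a constant gain per prime in such a tower is borrowed from OpenAI's disproof of the unit distance conjecture (see \cite{ABG}), and the use of primes of inertia degree two from Sawin \cite{Saw}. Congruence classes that contain no small matrices also appear in work of Kamber and Varj\'u \cite{KV}. Gluing along slits is a standard device in the theory of translation surfaces.

\section{Preliminaries}

This section describes two ways of producing surfaces and records the estimates on primes that we need. All surfaces are oriented, and closed geodesics are unoriented.

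\subsection{Surfaces from quaternion algebras}\label{sec_quat}

For the facts in this subsection, see \cite[Chapters 7, 8 and 11]{MR}. Let $K\subset\R$ be a totally real field of even degree $d$, with ring of integers $O_K$ and discriminant $\Delta$. Fix a prime $\fl$ of $K$ above $2$. There is a quaternion algebra over $K$ that is ramified exactly at $\fl$ and at the $d-1$ real places other than the identity. Let $\OO$ be a maximal order in it and $\OO^1$ the group of elements of $\OO$ of reduced norm $1$.

The group $\OO^1$ is a cocompact lattice in $\SL_2(\R)$, and
\begin{equation}\label{eq_area}
\area(\OO^1\backslash\HH)=8\pi A_0,\qquad A_0=\frac{\Delta^{3/2}\zeta_K(2)(\Nm\fl-1)}{(4\pi^2)^d}\le\Delta^{3/2}.
\end{equation}
The inequality follows from $\zeta_K(2)\le\zeta(2)^d$ and $\Nm\fl\le2^d$. Consequently, a torsion-free subgroup $\Gamma<\OO^1$ of finite index defines a closed surface of genus $1+A_0[\OO^1:\Gamma]$. If $\beta\in O_K\setminus\fl$, then strong approximation shows that reduction modulo $\beta$ is a surjection
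\[
\OO^1\to\SL_2(O_K/\beta).
\]

An element $\gamma\in\OO^1$ of trace $t$ satisfies $\nrd(\gamma\mp1)=2\mp t$. Since the algebra is definite at every real embedding $\sigma\ne\mathrm{id}$, we have
\begin{equation}\label{eq_compact}
0<\sigma(2-t)\le4\qquad\text{for }\gamma\neq1\text{ and }\sigma\neq\mathrm{id}.
\end{equation}
If $|t|>2$, the translation length of $\gamma$ is $2\cosh^{-1}(|t|/2)\ge2\log(|t|/2)$.

\subsection{Surfaces from slits}

Fix $L\ge2$.

\begin{dff}
Let $X$ be a closed hyperbolic surface with $\sys(X)\ge L$. A \emph{slit} in $X$ is a geodesic segment of positive length at most $L/2$.
\end{dff}

Slits are embedded, and there is room for many of them:

\begin{lem}\label{lem_room}
If $\sys(X)\ge L$, then $X$ contains at least $\area(X)e^{-L/2}/(24L^2)$ slits of length $L/2$ at pairwise distance at least $L/2$.
\end{lem}

\begin{proof}
Take a maximal family of such slits, say with $b$ members. Every segment of length $L/2$ lies within distance $1$ of its points with integer parameter, of which there are at most $L$. Let $U$ be the union of the balls of radius $L/2+2$ about these points on the $b$ slits. Then $\area(U)\le bL\pi e^{L/2+2}$.

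By maximality, every segment of length $L/2$ comes within $L/2$ of the family, so one of its points with integer parameter lies in $U$. The geodesic flow preserves the Liouville measure, so $\area(X)\le L\cdot\area(U)$. Finally, $\pi e^2<24$.
\end{proof}

Now take finitely many closed hyperbolic surfaces $X_i$ of systole at least $L$, containing finitely many slits and marked points. We make two assumptions:
\begin{itemize}
\item[--] Any two slits or marked points in the same $X_i$ are at distance at least $L/2$.
\item[--] The slits are grouped in pairs. The two slits of the $j$th pair have the same length $s_j$ and lie in different surfaces.
\end{itemize}
Cut along all slits. For each pair, glue the left bank of each slit isometrically to the right bank of the other. We assume that the resulting closed surface $Y$ is connected. It carries a metric of curvature $-1$ with cone angles $4\pi$ at the ends of the slits. The banks of the $j$th pair form a simple closed curve $\kappa_j$ of length $2s_j$, and counting Euler characteristics gives
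\begin{equation}\label{eq_genus}
\mathrm{genus}(Y)-1=\sum_i(\mathrm{genus}(X_i)-1)+\#\{\text{pairs}\}.
\end{equation}
The cone metric makes $Y$ a Riemann surface. Let $S$ be the complement of the marked points in $Y$, equipped with its complete hyperbolic metric.

\begin{prp}\label{prp_glue}
The curves $\kappa_j$ are homotopic in $S$ to distinct, disjoint simple closed geodesics, of lengths $\ell(\kappa_j)\ge2s_j$. Every primitive closed geodesic of $S$ that is shorter than $L$ is one of these.
\end{prp}

\begin{proof}
In a conformal coordinate, the cone metric has a continuous density and has curvature $-1$ wherever this density is nonzero. By Ahlfors' version of the Schwarz lemma \cite{Ahl}, it is pointwise at most the hyperbolic metric of $S$.

The cone metric on $Y$ is locally $\mathrm{CAT}(-1)$. Each $\kappa_j$ is a closed local geodesic, since it makes an angle $2\pi$ on both sides at the cone points. Hence $\kappa_j$ is essential in $Y$ and is the unique shortest curve in its free homotopy class \cite{BH}. This proves the first statement.

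For the second, it suffices to prove that a closed curve $c\subset S$ of cone length less than $L$ is trivial, peripheral, or homotopic to a power of some $\kappa_j$. We may assume that $c$ is piecewise geodesic and transverse to the $\kappa_j$.

Call the lifts of the slits and marked points of $X_i$ to $\HH$ \emph{obstacles}. Distinct obstacles are at distance at least $L/2$. For two lifts of the same slit, this holds because $\sys(X_i)\ge L$ and the slit has length at most $L/2$. So the open $L/2$-neighborhood of an obstacle meets no other obstacle. A curve in this neighborhood that does not cross the obstacle can be pushed radially onto its banks, or onto a small circle if the obstacle is a point. This homotopy descends to $S$.

\textbf{Case 1.} Suppose that $c$ meets no $\kappa_j$. Then $c$ lies in some $X_i$ and is shorter than its systole, so it lifts to a closed curve in $\HH$. The convex hull of the lift has diameter less than $L/2$. If the hull meets no obstacle, then $c$ is trivial. Otherwise the hull lies in the open $L/2$-neighborhood of an obstacle, and we push $c$ as above.

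\textbf{Case 2.} Suppose that $c$ meets $\kappa_j$. Then it meets no other such curve, since these are at distance at least $L/2$ from $\kappa_j$. So $\kappa_j$ cuts $c$ into arcs. The two slits of the pair lie in different surfaces, so each arc lies in one $X_i$ and has both ends on the same slit.

Each point of $\kappa_j$ has a position in $[0,s_j]$ along the slits. Consider an arc whose ends have positions differing by $u\le L/2$, and lift it to $\HH$. If both ends of the lift lie on the same obstacle, the arc has length at least $u$. Otherwise it has length at least $L-u\ge L/2$, because closing it up along the slit gives an essential loop in $X_i$.

Two arcs of the second kind would make $c$ too long. So would exactly one, since the remaining arcs would then have total length at least $u$. Hence all arcs are of the first kind. Each has length less than $L$, so it stays in the open $L/2$-neighborhood of its obstacle and can be pushed into $\kappa_j$.
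\end{proof}

\subsection{Counting primes}

For the rest of the paper, $z$ is a real parameter and
\begin{gather*}
3\cdot10^6\le z\le6.2\cdot10^6,\qquad y=4.4\sqrt z,\\
P=\{p\text{ prime}:y<p\le z\},\qquad M_0=e^{0.97z}.
\end{gather*}
All asymptotic statements below are uniform in $z$. We write $\omega(M)$ for the number of prime factors of $M$ and $\theta(x)=\sum_{p\le x}\log p$. We use the following published estimates.
\begin{itemize}
\item[--] $\pi(x)\ge x/(\log x-1)$ for $x\ge5393$, and $\pi(x)\le x/(\log x-1.1)$ for $x\ge60184$ \cite{Dus}.
\item[--] $\pi(x)<1.26\,x/\log x$ for $x>1$, and $x-2.06\sqrt x<\theta(x)<x$ for $0<x\le10^8$ \cite{RS}.
\item[--] $|\pi(x;m,u)-\mathrm{Li}(x)/\varphi(m)|\le2.734\sqrt x/\log x$ for $2\le x\le10^{11}$, $m\le10^5$ and $\gcd(u,m)=1$ \cite[Theorem 1.9]{BMOR}.
\end{itemize}

\begin{lem}\label{lem_primes}
The following inequalities hold.
\begin{itemize}
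\item[(a)] $\pi(y)\ge4+2\sqrt{\pi(z)}$.
\item[(b)] $\sum_{p\in P}\log p\ge0.995z$.
\item[(c)] $\pi(z;m,u)\le0.073z/\varphi(m)+z/9400$ whenever $\gcd(u,m)=1$.
\item[(d)] If $M\ge M_0$ is a product of distinct primes in $P$, then
\[
\tfrac14(\omega(M)-1)\log2\ge0.0097z+0.755y+253 .
\]
\end{itemize}
\end{lem}

\begin{proof}
For (a), the ratio $(\log y-1)/\sqrt{\log z-1.1}$ increases with $z$ and is less than $2.178$ at $z=6.2\cdot10^6$. Therefore
\[
\frac{\pi(y)-2\sqrt{\pi(z)}}{\sqrt z}\ge\frac{4.4-2\cdot 2.178}{\log y-1}>0.005>\frac4{\sqrt z}.
\]
Part (b) follows from $\theta(z)-\theta(y)\ge z-6.46\sqrt z$. For $m\le10^5$, part (c) follows from $\mathrm{Li}(z)\le0.073z$ and $2.734\sqrt z/\log z\le z/9400$. For larger $m$, it follows from the trivial bound $z/m+1$.

For (d), the primes in $P$ that do not divide $M$ have logarithms that exceed $8.93$ and sum to at most $0.03z$. Also $\pi(y)+1\le y/7$. Hence
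\[
\omega(M)-1\ge\frac z{\log z-1}-0.0034z-\frac y7 .
\]
Since $\frac14\log2>0.1732$, it suffices to check that
\[
\frac{0.1732}{\log z-1}-\frac{3.44}{\sqrt z}-\frac{253}z\ge0.0103 .
\]
On our range, the left side first increases and then decreases. It exceeds $0.01037$ at both endpoints.
\end{proof}

\section{Pairs of primes}

Here we construct the fields $E\subset K$, and then an element of $K$ whose residues match up the primes above $P$. Put
\[
\nu=2^{144},\qquad V=e^{y/2+7}.
\]

\subsection{The fields}

The following argument is the cutting method of \cite{HMR}, used as in \cite{Saw}.

\begin{prp}\label{prp_fields}
For every sufficiently large power of two $d$, there are a totally real field $K$ of degree $d$ and a subfield $E\neq\Q$ with $[K:E]=\nu$ such that:
\begin{itemize}
\item[1.] The discriminant of $K$ satisfies $\Delta\le e^{(y/2+2)d}$, and $K$ has a prime $\fl$ above $2$ with $\Nm\fl\le2^{d/2}$.
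\item[2.] Every $p\in P$ is unramified in $K$. Every prime of $E$ above $p$ has norm $p^2$ and splits completely in $K$.
\end{itemize}
\end{prp}

\begin{proof}
Let $R$ be the set of odd primes up to $y$ and let $r=\pi(y)-1$ be its size. Consider the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $R$. Since $3\in R$, the Shafarevich--Koch formulas \cite[Theorems 11.5 and 11.8]{Koch} show that this group has generator rank $r-1$ and relation rank at most $r-1$.

Its inertia groups are tame, hence procyclic. Add as relations the square of a generator of inertia at each prime of $R$, and the square of a Frobenius element at each prime of $P$. These relations lie in the Frattini subgroup, so the quotient $G$ still has generator rank $r-1$. By Lemma \ref{lem_primes}(a), its relation rank is at most
\[
2r-1+|P|=\pi(z)+r-2\le\frac{(r-3)^2}4+r-2=\frac{(r-1)^2}4 .
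\]
The Golod--Shafarevich theorem now shows that $G$ is infinite.

For large $d$, the Frattini subgroup of $G$ therefore contains an open normal subgroup of index $d/4$ in $G$. Let $K_1$ be its fixed field. It is ramified only in $R$, tamely and with index at most $2$, so its root discriminant is at most $e^{\theta(y)/2}<e^{y/2}$.

Put $K=K_1(\sqrt2,\sqrt3)$. The prime $2$ is unramified in $K_1$ and totally ramified in $\Q(\sqrt2,\sqrt3)$. So $K$ has degree $d$, and the primes above $2$ have norm at most $2^{d/4}$. The field $\Q(\sqrt2,\sqrt3)$ has root discriminant $2304^{1/4}<e^2$, which proves item 1. The field $K$ is Galois over $\Q$, and each $p\in P$ is unramified in $K$ with inertia degree at most $2$.

The field $K_1$ contains $\sqrt q$ for the primes $q\in R$ with $q\equiv1\pmod 4$, and $\sqrt{3q}$ for the other $q\in R$. Hence $K$ contains $K_*=\Q(\sqrt q:q\le y\text{ prime})$. The least quadratic non-residue modulo $p\in P$ is a prime less than $\sqrt p+1<y$. So $p$ has inertia degree $2$ already in $K_*$. For large $d$, the $2$-group $\mathrm{Gal}(K/K_*)$ has a subgroup of order $\nu$, and we let $E$ be its fixed field.
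\end{proof}

Fix such fields, with $K\subset\R$. There are $d/2$ primes of $K$ above each $p\in P$. If $\fP$ is one of them and lies above the prime $\fp$ of $E$, then $K_\fP=E_\fp$. We write $\alpha_\fP\in E_\fp$ for the image of an element $\alpha\in K$.

\subsection{Pairing by residues}

\begin{dff}
Let $\alpha\in O_K$ and $p\in P$. An \emph{$\alpha$-pair} above $p$ consists of two distinct primes $\fP,\fP'$ of $K$ above $p$ that lie above the same prime $\fp$ of $E$, do not divide $\alpha$, and satisfy
\[
\alpha_\fP^2+\alpha_{\fP'}^2\equiv0\pmod{\fp^2}.
\]
\end{dff}

We can choose $\alpha$ so that almost all primes are paired, while also prescribing the sizes of its conjugates.

\begin{prp}\label{prp_pairs}
Let $d$ be sufficiently large. For each real embedding $\sigma$ of $K$, let $a_\sigma>0$, and suppose that $\prod_\sigma a_\sigma=V^d$. Then there is $\alpha\in O_K\setminus\fl$ with $a_\sigma\le\sigma(\alpha)\le2a_\sigma$ for all $\sigma$, together with $m_p$ disjoint $\alpha$-pairs above each $p\in P$, such that
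\begin{equation}\label{eq_pairs}
\sum_{p\in P}\left(1-\frac{4m_p}d\right)\le1 .
\end{equation}
\end{prp}

\begin{proof}
Let $f$ be the density of $1+(U_1+U_2+U_3)/3$, where the $U_i$ are independent and uniform on $[0,1]$. It is supported on $[1,2]$, and
\[
|\hat f(u)|=\left|\frac{\sin(\pi u/3)}{\pi u/3}\right|^3\le\frac8{(1+|u|)^3}.
\]
Give $\alpha\in O_K$ the weight $w(\alpha)=\prod_\sigma f(\sigma(\alpha)/a_\sigma)$.

\begin{clm}
If $\fm$ is a nonzero ideal with $\Nm\fm\le2^{d/2}$, then every residue class modulo $\fm$ has total weight $(1+\epsilon)V^d/(\sqrt\Delta\,\Nm\fm)$ with $|\epsilon|\le2^{-d/2}$.
\end{clm}

Let $\mathfrak d$ be the different of $K$. By Poisson summation,
\[
|\epsilon|\le\sum_{u\in\Lambda\setminus\{0\}}\ \prod_\sigma|\hat f(u_\sigma)|,\qquad\Lambda=\{(a_\sigma\sigma(\xi))_\sigma:\xi\in\fm^{-1}\mathfrak d^{-1}\}.
\]
Since $V^d\ge72^d\Delta$, every nonzero $u\in\Lambda$ satisfies $\prod|u_\sigma|\ge72^d/\Nm\fm\ge1$. In particular, the open unit cubes centered at the points of $\Lambda$ are disjoint. Comparison with an integral gives
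\[
\sum_{u\in\Lambda}\prod_\sigma(1+|u_\sigma|)^{-2}\le\left(\frac94\int_\R\frac{dv}{(1+|v|)^2}\right)^d=\left(\frac92\right)^d .
\]
The remaining factor $\prod(1+|u_\sigma|)^{-1}$ is at most $\Nm\fm/72^d$. Hence $|\epsilon|\le8^d(9/2)^d\,\Nm\fm/72^d=2^{-d}\,\Nm\fm$, which proves the Claim.

Now choose $\alpha$ at random, with probability proportional to $w(\alpha)$. Fix a prime $\fp$ of $E$ above $p\in P$. The ring $O_E/\fp^2$ has $p^4$ elements. For an element $c$ of this ring, let $n_c$ be the number of primes $\fP$ above $\fp$ with $\alpha_\fP\equiv c$. Apply the Claim with $\fm=\fP^2\fP'^2$. It shows that, as $d\to\infty$, the $\nu$ residues $\alpha_\fP$ are asymptotically uniform and pairwise independent. So for $c\ne c'$,
\[
\mathbb E\,n_c=\nu p^{-4}+o(1),\qquad\mathbb E\,(n_c-n_{c'})^2=2\nu p^{-4}+o(1).
\]

The residue field has $p^2$ elements, so by Hensel's lemma $O_E/\fp^2$ contains a square root $i$ of $-1$. Its units can therefore be partitioned into fewer than $p^4/2$ sets of the form $\{c,ic\}$. Each such set yields $\min(n_c,n_{ic})$ disjoint $\alpha$-pairs and leaves $|n_c-n_{ic}|$ primes unpaired. The primes dividing $\alpha$ also remain unpaired. By the Cauchy--Schwarz inequality, the expected number of unpaired primes above $\fp$ is at most
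\[
\nu p^{-2}+\frac{p^4}2\sqrt{2\nu p^{-4}}+o(1)\le\nu\left(p^{-2}+\frac{p^2}{\sqrt\nu}\right)+o(1).
\]

The proportion of unpaired primes above $p$ is $1-4m_p/d$. Since $z<2^{23}$, the left side of \eqref{eq_pairs} has expectation at most
\[
\frac1{y-1}+\frac{z^3}{2^{72}}+o(1)<\frac14 .
\]
So \eqref{eq_pairs} fails with probability less than $\frac14$. By the Claim with $\fm=\fl$, the probability that $\alpha\in\fl$ is at most $\frac12+o(1)$. Hence some $\alpha$ has all the required properties.
\end{proof}

\section{Construction of surfaces with large systole}

We first construct arithmetic surfaces and then glue them to reach every genus. The gluing uses a whole family of arithmetic surfaces, so we keep track of how their genera factor.

\begin{thm}\label{thm_arith}
Let $d$ be a sufficiently large power of two. There are a number $A>0$ and, for each $p\in P$, a positive integer $h_p$, such that
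\[
\log A\le(2.25y+27)d,\qquad h_p\le p^{3d},\qquad h_p\mid\left(p^6(p^4-1)\right)^{d/2},
\]
with the following property. For every product $M\ge M_0$ of distinct primes in $P$, there is a closed arithmetic surface $X_M$ with
\begin{equation}\label{eq_sys}
\sys(X_M)\ge(3.88z+2y-175)\,d
\end{equation}
and
\begin{equation}\label{eq_gen}
\mathrm{genus}(X_M)-1=A\prod_{p\mid M}h_p\le A\,M^{3d}\,2^{-(\omega(M)-1)d/4}.
\end{equation}
\end{thm}

\begin{proof}
Take $K$, $E$ and $\fl$ from Proposition \ref{prp_fields}, and $\OO$ as in Section \ref{sec_quat}. Put
\[
a=\frac{2\sqrt\nu}{M_0},\qquad b=\frac{V^d}{a^{d-1}}.
\]
Apply Proposition \ref{prp_pairs} with $a_{\mathrm{id}}=b$ and $a_\sigma=a$ for $\sigma\ne\mathrm{id}$. This gives an element $\alpha$ and a collection of disjoint $\alpha$-pairs, which we use for all $M$.

Let $\beta=M\alpha$. Call a family of signs $\varepsilon_\fP=\pm1$, indexed by the primes of $K$, \emph{admissible} if the two signs agree on each chosen pair above a prime dividing $M$, and all other signs are $+1$. Define
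\[
\Gamma_M=\{\gamma\in\OO^1:\text{ for some admissible }\varepsilon,\ \ \varepsilon_\fP\gamma-1\in\beta\OO_\fP\text{ for all }\fP\}.
\]
This is the preimage of a central subgroup of $\SL_2(O_K/\beta)$ of order $\prod_{p\mid M}2^{m_p}$. For $\gamma\in\Gamma_M$ of trace $t$, put
\[
\Phi=\Tr_{K/E}\left(\frac{2-t}{\beta^2}\right)\in E .
\]

\begin{clm}
$\Phi$ is an algebraic integer.
\end{clm}

Let $\varepsilon$ be the family of signs belonging to $\gamma$. For every $\fP$, the element $2-\varepsilon_\fP t=\nrd(\varepsilon_\fP\gamma-1)$ is divisible by $\beta^2$ at $\fP$. So $(2-t)/\beta^2$ is integral at $\fP$ if $\varepsilon_\fP=1$, and it differs from $4/\beta^2$ by a local integer if $\varepsilon_\fP=-1$.

At a prime $\fp$ of $E$, the number $\Phi$ is the sum of the local traces at the primes $\fP$ above $\fp$. The primes with $\varepsilon_\fP=-1$ come in $\alpha$-pairs. Up to a local integer, each pair contributes
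\[
\frac4{M^2}\left(\frac1{\alpha_\fP^2}+\frac1{\alpha_{\fP'}^2}\right)=\frac{4(\alpha_\fP^2+\alpha_{\fP'}^2)}{M^2\alpha_\fP^2\alpha_{\fP'}^2}.
\]
The denominator has valuation $2$ at $\fp$, and the numerator has valuation at least $2$. This proves the Claim.

Now suppose that $\gamma\ne1$. For $\sigma\neq\mathrm{id}$ we have $\sigma(\beta)\ge M_0a=2\sqrt\nu$, so \eqref{eq_compact} gives
\[
0<\sigma\left(\frac{2-t}{\beta^2}\right)\le\frac1\nu .
\]
Each conjugate of $\Phi$ under a non-identity embedding of $E$ is a sum of $\nu$ such terms, and so lies in $(0,1]$. Such an embedding exists because $E\ne\Q$. Thus $\Phi$ is a nonzero integer of $E$, and
\[
1\le|\Nm_{E/\Q}\Phi|\le|\Phi|\le\frac{\nu-1}\nu+\frac{|2-t|}{(M_0b)^2}.
\]
Since $M_0b=(M_0V)^d/(2\sqrt\nu)^{d-1}$, we obtain
\[
|2-t|\ge\frac{(M_0b)^2}\nu=4T,\qquad\text{where }T=\frac{(M_0V)^{2d}}{(4\nu)^d}>1 .
\]
Hence $|t|\ge2T>2$. So every nontrivial element of $\Gamma_M$ is hyperbolic, and $X_M=\Gamma_M\backslash\HH$ is a closed surface with
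\[
\sys(X_M)\ge2\log T=(3.88z+2y+28-292\log2)\,d .
\]
This implies \eqref{eq_sys}.

It remains to compute the genus. For $\fP$ above $p\in P$, let $k_\fP=p^6$ if $\fP$ divides $\alpha$, and $k_\fP=p^6-p^2$ otherwise. This is the factor by which the order of $\SL_2(O_K/\alpha)$ grows when the modulus is multiplied by $\fP$. By Section \ref{sec_quat}, the equality in \eqref{eq_gen} holds with
\[
A=A_0\,|\SL_2(O_K/\alpha)|,\qquad h_p=2^{-m_p}\prod_{\fP\mid p}k_\fP .
\]
The number $h_p$ is an integer because $k_\fP$ is even for paired primes. It divides $(p^6(p^4-1))^{d/2}$ and is at most $2^{-m_p}p^{3d}$. The terms of \eqref{eq_pairs} are non-negative, so $\sum_{p\mid M}m_p\ge(\omega(M)-1)d/4$. This gives the inequality in \eqref{eq_gen}. Finally, \eqref{eq_area} and $\Nm\alpha\le(2V)^d$ give
\[
\log A\le\tfrac32\log\Delta+3d\log(2V)\le(2.25y+27)d.\qedhere
\]
\end{proof}

We next select surfaces $X_M$ whose genera can be combined to approximate a given $g$.

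\begin{lem}\label{lem_family}
Let $g$ be sufficiently large and $L=\frac{301}{225}\log g$. There are closed arithmetic surfaces $S_1,\dots,S_J$ of systole at least $L$, with $J$ bounded independently of $g$, and a number $B\ge1$, such that the integers
\[
a_j=\mathrm{genus}(S_j)-1,\qquad\delta_j=\gcd(a_1,\dots,a_j)
\]
satisfy
\[
B\max_ja_j=o(g),\qquad\delta_{j-1}/\delta_j\le B\quad(2\le j\le J),\qquad\delta_J\le g^{0.29}.
\]
\end{lem}

\begin{proof}
As $z$ runs through its range, $3.88z+2y-175$ varies by a factor greater than $2$. So we can choose $z$ and a power of two $d$ with $L=(3.88z+2y-175)d$. Then $d\to\infty$ as $g\to\infty$, and
\begin{equation}\label{eq_logg}
\log g\ge(2.9003z+1.495y-131)\,d\ge2.9zd .
\end{equation}

Call a set $F\subset P$ \emph{light} if $\sum_{p\in F}\log p\le0.025z$. For a light set $F$, multiply the primes of $P\setminus F$ in increasing order until the product first reaches $M_0$, and call this product $M(F)$. It exists by Lemma \ref{lem_primes}(b), and $M_0\le M(F)<zM_0$. List the light sets as $F_1,\dots,F_J$ in order of non-decreasing cardinality. Put $S_j=X_{M(F_j)}$ and $B=z^{3d}$. By \eqref{eq_sys}, all $S_j$ have systole at least $L$.

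By \eqref{eq_gen}, Lemma \ref{lem_primes}(d) and $6\log z<94$,
\begin{align*}
\frac1d\log(Ba_j)&\le(2.25y+27)+2.91z+94-(0.0097z+0.755y+253)\\
&=2.9003z+1.495y-132 .
\end{align*}
Comparing with \eqref{eq_logg}, we find $Ba_j\le e^{-d}g=o(g)$.

For $j\ge2$, choose $p\in F_j$. Then $F_j\setminus\{p\}=F_i$ for some $i<j$, and every prime factor of $M(F_i)$ other than $p$ divides $M(F_j)$. Hence $a_i$ divides $h_pa_j$. It follows that $\delta_{j-1}$ divides $h_p\delta_j$, and so $\delta_{j-1}/\delta_j\le h_p\le B$.

To bound $\delta_J$, write $\delta_J=AH$, where $H$ is the greatest common divisor of the integers $\prod_{p\mid M(F_j)}h_p$. For a prime power $m$, let $\rho(m)$ be the number of solutions of $u^4\equiv1\pmod m$. Then $\rho(m)\le4$ for odd $m$ and $\rho(m)\le8$ in general. Let $N(m)$ be the number of $p\in P$ with $m\mid p^4-1$. By Lemma \ref{lem_primes}(c),
\begin{equation}\label{eq_Nm}
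N(m)\le\rho(m)\left(\frac{0.073z}{\varphi(m)}+\frac z{9400}\right).
\end{equation}

Call $m$ \emph{small} if $\varphi(m)<120\rho(m)$. For a prime $q$, let $m(q)$ be the least power of $q$ that is not small, and put
\[
F(q)=\{p\in P:p=q\text{ or }m(q)\mid p^4-1\}.
\]
This set is light, because \eqref{eq_Nm} gives
\[
\sum_{p\in F(q)}\log p\le\left(1+\frac{0.073z}{120}+\frac{8z}{9400}\right)\log z<0.025z .
\]
Use $M(F(q))$ to bound the exponent of $q$ in $H$. Since $h_p$ divides $(p^6(p^4-1))^{d/2}$, this exponent is at most $\frac d2\sum N(m)$, where the sum is over the small powers $m$ of $q$.

The small prime powers are the powers of $2$ up to $1024$ and some odd prime powers below $480$. Writing $\Lambda$ for the von Mangoldt function, direct summation over them gives
\[
\sum_{m\text{ small}}\frac{\Lambda(m)\rho(m)}{\varphi(m)}<19,\qquad\sum_{m\text{ small}}\Lambda(m)\rho(m)<2100 .
\]
Therefore
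\[
\log H\le\frac d2\left(0.073\cdot19+\frac{2100}{9400}\right)z<0.81zd .
\]
Since $\log A<0.01zd$, we conclude from \eqref{eq_logg} that $\log\delta_J<0.82zd<0.29\log g$.
\end{proof}

Gluing covers of these surfaces gives the result announced in the introduction.

\begin{cor}\label{cor_main}
There is $g_0$ with the following property. Let $g\ge g_0$ and
\[
L=\left(\frac43+\frac1{225}\right)\log g .
\]
Let $n,k\ge0$ be integers with $n+k\le g^{0.33}$, and let $\lambda_1,\dots,\lambda_k\in(0,L)$. Then there is a complete hyperbolic surface of finite area, of genus $g$ and with $n$ cusps, that has exactly $k$ primitive closed geodesics shorter than $L$. These geodesics are simple and disjoint, and have lengths $\lambda_1,\dots,\lambda_k$.

In particular, for every $g\ge g_0$ there is a closed hyperbolic surface of genus $g$ with systole at least $L$.
\end{cor}

\begin{proof}
Use the notation of Lemma \ref{lem_family}. Let $W$ be the largest multiple of $\delta_J$ that is at most $g-1-J-k$. Then $W=(1-o(1))g$.

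The class of $a_j$ generates the cyclic group $\delta_j\mathbb Z/\delta_{j-1}\mathbb Z$, which has order at most $B$. So for $j=J,J-1,\dots,2$ in turn, we can choose an integer $0\le c_j<B$ such that $W-\sum_{i\ge j}c_ia_i$ is divisible by $\delta_{j-1}$. Since $\delta_1=a_1$, we arrive at
\[
W=\sum_{j=1}^Jc_ja_j
\]
with $c_1$ an integer. The terms with $j\ge2$ sum to $o(g)$. Hence $c_1a_1=(1-o(1))g$, and $c_1\to\infty$.

A closed surface of positive genus has connected covers of every degree. Let $X_0$ and $X_1$ be connected covers of $S_1$ of degrees $\lfloor c_1/2\rfloor$ and $\lceil c_1/2\rceil$. For each $j\ge2$ with $c_j>0$, let $X_j$ be a connected cover of $S_j$ of degree $c_j$. All these surfaces have systole at least $L$, and $\sum(\mathrm{genus}(X_i)-1)=W$. By \eqref{eq_genus}, we need exactly $g-1-W$ pairs of slits, and
\[
J+k\le g-1-W<J+k+\delta_J .
\]

Both $X_0$ and $X_1$ have area at least $g$, and $ge^{-L/2}=g^{149/450}>g^{0.331}$. By Lemma \ref{lem_room}, for large $g$ each of them contains at least $2g^{0.33}\ge J+k+\delta_J+n$ slits of length $L/2$ at pairwise distance at least $L/2$.

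Join each $X_j$ with $j\ge2$ to $X_0$ by one pair of slits of length $L/2$. Use all remaining pairs to join $X_0$ to $X_1$; there are at least $k+1$ of these. Mark one point on each of $n$ unused slits of $X_0$. Finally, in $k$ of the pairs joining $X_0$ to $X_1$, replace the slits by their initial segments of lengths $s_1,\dots,s_k\in(0,L/2]$.

We obtain a hyperbolic surface $S(s)$ of genus $g$ with $n$ cusps. The curves coming from pairs of full length have hyperbolic length at least $L$. So by Proposition \ref{prp_glue}, the only primitive closed geodesics of $S(s)$ that can be shorter than $L$ are those homotopic to the curves $\kappa_1,\dots,\kappa_k$ coming from the shortened pairs. This finishes the proof if $k=0$.

For $k>0$, we choose $s$ so that $\ell(\kappa_j)=\lambda_j$ for all $j$. We use three observations.
\begin{itemize}
\item[1.] The lengths $\ell(\kappa_j)$ depend continuously on $s$. Indeed, stretching along the slits gives quasiconformal maps $S(s)\to S(s')$ whose dilatation tends to $1$ as $s'\to s$. Such maps distort geodesic lengths by at most their dilatation \cite{Wol}.
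\item[2.] If $s_j=L/2$, then $\ell(\kappa_j)\ge L>\lambda_j$ by Proposition \ref{prp_glue}.
\item[3.] As $s_j\to0$, the length $\ell(\kappa_j)$ tends to $0$, uniformly in the other parameters. To see this, consider the annulus of points of $X_0$ at distance between $s_j$ and $1$ from the initial point of the slit. It embeds conformally in $S(s)$, with core homotopic to $\kappa_j$. Its modulus $\mu$ tends to infinity, and $\ell(\kappa_j)\le\pi/\mu$ by the Schwarz lemma.
\end{itemize}
For small $\epsilon>0$, the function $\ell(\kappa_j)-\lambda_j$ is therefore negative on the face $s_j=\epsilon$ of the cube $[\epsilon,L/2]^k$ and positive on the opposite face. By the Poincar\'e--Miranda theorem, these $k$ functions have a common zero.
\end{proof}

We end with two remarks on the scope of the result. First, the surfaces $S_j$ of Lemma \ref{lem_family} have genus less than $g$. So the constant $\frac43+\frac1{225}$ is also reached by a sequence of congruence surfaces. This is consistent with \cite{Mak}, because the degrees of their trace fields are unbounded.

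Second, a pair of primes above $p$ contributes about $12\log p$ to the logarithm of the genus and saves $\log2$. The primes must be numerous enough for these savings to outweigh the discriminant of the tower, which is why the gain over $\frac43$ is small. Whether the maximal systole in genus $g$ is $(2-o(1))\log g$ remains open.

\end{document}
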